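# One word suffices: values of non-power words in alternating groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larsen and Shalev proved that, for a word $w\neq1$, every element of a large alternating group is a product of two values of $w$. We show that if $w$ is not a proper power, then every even permutation moving at least $N(w)$ points is a single value of $w$. For small cancellation words, and hence for almost all words, we prove that $w(A_n)=A_n$ for all large $n$. We also solve two problems of Larsen and Shalev on arbitrary words.

## 1. Introduction

Let $w\ne1$ be an element of the free group $F$ on $x_1,\dots,x_d$, and let $w(G)$ be its set of values in a group $G$.

**Previous results.** Larsen and Shalev [LS] proved that $w_1(A_n)w_2(A_n)=A_n$ for nontrivial words $w_1,w_2$ and large $n$. Larsen, Shalev and Tiep [LST] extended this to all large finite simple groups. The underlying theorem on squares of conjugacy classes was strengthened in [LS′], [KLS] and [KLMS]. All these results need two factors.

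One factor cannot suffice for proper powers. Shalev conjectured that it does suffice for all other words: $w(A_n)=A_n$ for large $n$ (see the introduction of [ST]). This is known for special words, such as the commutator [Or] and products of words in disjoint variables [LS]. For a general non-power word, the best results I know are the following, valid for large $n$.

- $|w(A_n)|\ge n^{-C}|A_n|$ for an absolute constant $C$ [LS]. The arXiv version of [LS], whose numbering we follow, has $C=4+\varepsilon$.
- $w(A_n)$ contains some permutation with at most 23 cycles [LS].
- $w(S_n)$ is $\varepsilon$-dense in the normalized Hamming metric (Schneider and Thom [ST]).

These do not show that a positive proportion of $A_n$ consists of values.

**New results.**

**Theorem A.** *If $w\neq1$ is not a proper power, there is $N=N(w)$ such that, for every $n$, every element of $A_n$ moving at least $N$ points lies in $w(A_n)$.*

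Thus $w(A_n)$ misses only a bounded number of conjugacy classes, containing at most $n^N$ elements in all. For such words the second factor in the Larsen–Shalev theorem can be replaced by a two-element set: $w(A_n)\{1,\tau\}=A_n$ whenever $\tau\in A_n$ moves at least $2N$ points.

A cyclically reduced word of length $\ell$ satisfies $C'(\lambda)$ if distinct cyclic permutations of $w^{\pm1}$ have no common prefix of length at least $\lambda\ell$.

**Theorem B.** *If $w\ne1$ is cyclically reduced, is not a proper power, and satisfies $C'(1/16)$, then $w(A_n)=A_n$ for all sufficiently large $n$.*

For $d\ge2$, the proportion of cyclically reduced words satisfying these hypotheses tends to 1 with the length [AO].

The following corollary covers all words. Parts (ii) and (iii) answer Problems 1.10 and 1.4 of [LS].

**Corollary C.** *Write $w\neq 1$ as $v^e$, where $e\geq1$ and $v$ is not a proper power.*

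(i) *An element of $A_n$ moving at least $N(v)$ points lies in $w(A_n)$ if and only if it is an $e$-th power in $A_n$.*

(ii) *$n\,|w(A_n)|/|A_n|\to\infty$ as $n\to\infty$.*

(iii) *For large $n$, $w(A_n)$ contains a cycle of length greater than $n-2e$, and a permutation with at most three cycles, counting fixed points. The number three is best possible.*

We do not prove Shalev's conjecture for $A_n$ in full. Outside Theorem B, the finitely many cycle structures moving fewer than $N$ points remain open. We give no explicit bound for $N$.

**Method.** We construct finite $F$-sets containing configurations, called sockets, at which the cycles of $w$ can be cut and reconnected at will. The ordering of cells in §2 follows ideas of Helfer–Wise [HeW] and Louder–Wilton [LoW]; compare the alternating structures of [TS]. The trees in §§3 and 7 are variants of the walls of Lauer–Wise [LaW] and Wise [W1].

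**Quoted results.** For a cyclically reduced non-power $w\neq1$, put $G_k=F/\langle\!\langle w^k\rangle\!\rangle$.

- **(Q1)** No proper nonempty subword of $w$ is trivial in $G_1$ [We]. The group $G_1$ is locally indicable [Br], and hence has a left-invariant total order [BH].
- **(Q2)** For $k\ge2$, $w$ has order $k$ in $G_k$, and $G_k$ is hyperbolic [Ne] and virtually compact special [W2]. If $w$ satisfies $C'(1/6)$, then $G_1$ is hyperbolic and virtually compact special [W1, Ag].
- **(Q3)** In a hyperbolic virtually compact special group, every quasiconvex subgroup is separable, that is, an intersection of finite-index subgroups [HaW]. Here quasiconvex is equivalent to finitely generated and undistorted.
- **(Q4)** Every element of $A_m$ is a commutator in $S_m$, and in $A_m$ if $m\ge5$ [Or].
- **(Q5)** Free profinite groups are torsion-free [RZ].

One further standard fact is stated in §7.

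## 2. Flags and cells

To prove Theorem A, replace $w$ by $w'=w([y_1,z_1],\dots,[y_d,z_d])$. By the normal form in free products, $w'$ is nontrivial and not a proper power. Also $w'(S_n)\subseteq w(A_n)$. So in §§2–6 we assume that **$w\in[F,F]$ is a cyclically reduced non-power of length $\ell>0$**, and we look for values in $S_n$.

Actions are on the right. Call a cycle type *realizable* if it is the type of $w$ on a finite $F$-set. Realizable types are even, and are closed under disjoint union.

Fix a generator $x$ occurring in $w$. Let its occurrences, in order, be $x^{\epsilon_0},\dots,x^{\epsilon_{r-1}}$, with $\epsilon_i=\pm1$. Then $r\ge2$. Let $p_i$ be the prefix of $w$ ending just before occurrence $i$ if $\epsilon_i=1$, and just after it if $\epsilon_i=-1$. Put $p_r=wp_0$ and $g_i=p_i^{-1}p_{i+1}$. Indices of $g_i$ and $\epsilon_i$ are read modulo $r$.

Let $Y$ be an $F$-set. We identify $y\in Y$ with the $x$-edge leaving $y$ in the Schreier graph. A *flag over $y$* is a pair $(y,i)$ with $i\in\mathbb Z/r$, and $i$ is its *phase*. For a permutation $a$ of $Y$, define permutations of the flags by
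$$\Phi_a(y,i)=(y\,a^{\epsilon_i}g_i,\ i+1),\qquad \Phi=\Phi_{\mathrm{id}}.$$
A $\Phi$-orbit lists the successive $x$-edges on a path reading $\cdots www\cdots$. The *length* of an orbit, or of a piece of one, is its number of steps divided by $r$.

Substituting $ax$ for $x$ turns $w$ into a conjugate of $a^{\epsilon_0}g_0\cdots a^{\epsilon_{r-1}}g_{r-1}$. Hence:

$$\text{For finite }Y,\text{ the orbit lengths of }\Phi_a\text{ form a realizable type.}\tag{1}$$

Now take $Y=G_k$ with $k\ge2$, and call the $\Phi$-orbits *cells*. The cell $c$ of $(y,i)$ corresponds to the coset $yp_i^{-1}\langle w\rangle$, and to the closed path $\partial c$ reading $w^k$ from $yp_i^{-1}$. These paths generate the integral 1-cycles of the Cayley graph. Define the *height* of $c$ to be the image of $yp_i^{-1}$ in the left-ordered group $G_1$.

By (Q1), the elements $p_0,\dots,p_{r-1}$ are distinct in $G_1$. So the $r$ flags over an $x$-edge lie in cells of distinct heights, in an order depending only on the phases. In particular, a cell traverses each $x$-edge at most once. After renumbering the phases cyclically, there is $q$ with $0<q<r$ such that:

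> **(H)** Among the cells through an $x$-edge, the one passing in phase $0$ is strictly lowest, and the one passing in phase $q$ is strictly highest.

The numbering and $q$ do not depend on $k$.

Two distinct $x$-edges of a cell divide its cyclic sequence of flags into two arcs, each including both endpoints. Call the edges *opposed* if each arc contains a flag of phase $0$ and a flag of phase $q$.

**Lemma 1.** *Let $c_1,\dots,c_m$ be distinct cells, with $m\ge2$. Let $f_j$ be an $x$-edge of both $c_j$ and $c_{j+1}$, with indices modulo $m$. If $c_j$ has maximal or minimal height among these cells, then $f_{j-1}$ and $f_j$ are not opposed in $c_j$.*

*Proof.* Suppose $c=c_j$ has maximal height. By (H), its phase-0 edges lie in no other $c_i$. In particular, none of them is $f_{j-1}$ or $f_j$.

Join the midpoints of $f_{i-1}$ and $f_i$ by the forward arc of $\partial c_i$. The sum $z$ of these arcs is a 1-cycle, so $z=\sum_b n_b\,\partial b$, a finite sum over cells.

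Suppose some $b$ with $n_b\ne0$ is higher than $c$, and take a highest such $b$. By (H), a phase-0 edge of $b$ has coefficient $\pm n_b$ in $z$, yet lies in no $c_i$. This is impossible.

Therefore every phase-0 edge of $c$, oriented along $\partial c$, has coefficient $n_c$ in $z$. So the chosen arc of $c$ contains all of these edges or none, and one of the two arcs contains none.

For minimal height, use phase $q$ in the same way. ∎

## 3. Realizing patterns

A *pattern* $\Pi$ consists of:

- a finite set $E$;
- a partition of the flags $E\times\mathbb Z/r$ into *strands*;
- an integer *position* for each flag, congruent to its phase modulo $r$, with distinct positions within each strand.

The *graph* of $\Pi$ has the elements of $E$ and the strands as vertices. Each flag $(y,i)$ is an edge joining $y$ to its strand. We require this graph to be connected.

For $k\geq2$, call $\Pi$ *$k$-admissible* if, for any two positions $s<t$ in one strand, each of the intervals $[s,t]$ and $[t,s+kr]$ contains integers congruent to $0$ and to $q$ modulo $r$. In particular $t<s+kr$. A 2-admissible pattern is $k$-admissible for every $k\ge2$.

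A *copy* of $\Pi$ in an $F$-set $Y$ is an injection $\rho:E\to Y$, extended to flags, such that
$$\Phi^{t-s}(\rho\xi)=\rho\xi'$$
whenever $\xi,\xi'$ lie in one strand at positions $s,t$. The copy is *faithful* if distinct strands lie in distinct $\Phi$-orbits. The *span* of a strand is the piece of orbit from its first flag to its last.

**Proposition 2.** *A $k$-admissible pattern has a faithful copy*

(a) *in a finite $F$-set on which all cycles of $w$ have length $k$;*

(b) *in an $F$-set $H\backslash F$, with $H$ finitely generated, on which all orbits of $w$ are infinite.*

*Proof.* Let $T$ be the universal covering tree of the graph of $\Pi$. Its deck group $H$ is free of finite rank. Define $u_s\in F$ for $s\in\mathbb Z$ by $u_0=1$ and $u_{s+1}=u_sg_s$.

Fix a vertex $y_0$ of $T$ over $E$. Define $\rho$, from the vertices over $E$ to $F$, by $\rho(y_0)=1$ and
$$\rho(y')=\rho(y)u_s^{-1}u_t$$
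whenever $y,y'$ are joined to a common strand vertex by edges of positions $s,t$. Then $\theta(h)=\rho(hy_0)$ defines a homomorphism $H\to F$, and $\rho(hy)=\theta(h)\rho(y)$.

Project to $G_k$, and send each strand vertex to the cell containing its flags. This gives an $H$-equivariant map from $T$ to the bipartite incidence graph of $x$-edges and cells. By admissibility, distinct neighbours of a strand vertex go to opposed edges of its cell.

*Step 1: this map is injective.* It is locally injective, by admissibility and because the $r$ flags over an edge lie in distinct cells. If it is not injective, a shortest path joining two vertices with the same image maps to a simple cycle. This cycle has at least two cells, and it crosses all but at most one of them between opposed edges. Adjacent cells have different heights, so a highest and a lowest cell of the cycle are different. One of them contradicts Lemma 1.

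We now identify $T$ with its image. Since $H$ acts freely on $T$, it embeds in $G_k$, and hence in $F$. We obtain faithful copies of $\Pi$ in $H\backslash G_k$ and in $H\backslash F$.

A finite $w$-orbit on $H\backslash F$ would give a nontrivial element of $H$ conjugate to a power of $w$. That element would have finite order in $G_k$, whereas $H$ is torsion-free. This proves (b).

*Step 2: $H$ is undistorted in $G_k$.* Let $f_0,c_1,f_1,\dots,c_m,f_m$ be a geodesic in $T$, with $m\geq1$. Let $W$ be a path in the Cayley graph from the midpoint of $f_0$ to that of $f_m$, using $M$ edges wholly or partly. It suffices to show that $m=O(M)$.

Let $P_j$ be the forward arc of $\partial c_j$ between the midpoints of $f_{j-1}$ and $f_j$. Write
$$W=\sum_jP_j+\sum_b n_b\,\partial b.$$
Let $\mathcal B$ be the set of cells with $n_b\ne0$ other than the $c_j$, and let $\mathcal C=\mathcal B\cup\{c_1,\dots,c_m\}$. Put $z_b=n_b\partial b$ for $b\in\mathcal B$, and $z_{c_j}=P_j+n_{c_j}\partial c_j$. Then $W=\sum_{c\in\mathcal C}z_c$.

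Call a phase-0 edge of $c\in\mathcal C$ *active* if $z_c$ is nonzero on at least one of its halves. Each $b\in\mathcal B$ has $k\ge2$ active edges. Each $c_j$ has at least one, because its two arcs carry the coefficients $n_{c_j}+1$ and $n_{c_j}$, and $f_{j-1},f_j$ are opposed. An edge has phase 0 in only one cell, so there are at least $m+2|\mathcal B|$ active edges.

An active edge lying in only one cell of $\mathcal C$ is used by $W$, so there are at most $M$ of these. For each other active edge, draw an arrow from its phase-0 cell to one other cell of $\mathcal C$ containing it. By (H), arrows point strictly upwards.

The undirected multigraph formed by the arrows is a forest. Indeed, a lowest cell on a cycle would be the tail of both its arrows. The cycle would cross that cell between two distinct phase-0 edges, which are opposed. This contradicts Lemma 1.

Hence $m+2|\mathcal B|\le M+m+|\mathcal B|$, and so $|\mathcal B|\le M$. The chain
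$$\sum_j z_{c_j}=W-\sum_{b\in\mathcal B}z_b$$
therefore involves at most $(1+k\ell)M$ edges, all on the paths $\partial c_j$. It has the same boundary as $W$, so its support contains a path joining the midpoints of $f_0$ and $f_m$.

The path $\partial c$ of a cell meets only finitely many others, and $T$ has finitely many $H$-orbits of cells. So there is a constant $\Delta$ such that two cells of $T$ whose paths meet are at distance at most $\Delta$ in $T$. Thus $2m\le\Delta(1+k\ell)M+2$.

*Step 3: passage to a finite set.* By (Q2) and (Q3), the trivial subgroup and all finite-index subgroups of $H$ are separable in $G_k$. So $G_k$ embeds in its profinite completion $\widehat G_k$, and the closure $\overline H$ satisfies $\overline H\cap G_k=H$ and $\overline H\cong\widehat H$. By (Q5), $\overline H$ is torsion-free.

Choose a representative in $T$ of each vertex of the graph of $\Pi$. Let $\Omega\subset\widehat G_k$ consist of:

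- the finitely many elements of $G_k$ carrying one representative to another by left translation;
- all $\widehat G_k$-conjugates of $w,\dots,w^{k-1}$.

The set $\Omega$ is compact and disjoint from $\overline H$. Hence some open subgroup $U\supseteq\overline H$ misses $\Omega$. The finite $F$-set $(U\cap G_k)\backslash G_k$ satisfies (a). ∎

## 4. Sockets

Let $\alpha,\beta$ be formal letters, and put $\gamma=\alpha\beta\alpha^{-1}\beta^{-1}$. The *socket* is the following pattern.

Its set $E$ has ten elements $u_+,u_-$, for $u\in\{\alpha,\beta,\alpha\beta,\beta\alpha,\gamma\}$. Put $i(u)=0$ for $u=\alpha,\alpha\beta,\gamma$, and $i(u)=q$ for $u=\beta,\beta\alpha$. Write $[u]_\pm$ for the flag $(u_\pm,i(u))$. The strands are:

| Flags | Positions |
|---|---|
| $(u_+,i),\ (u_-,i)$, for each $u$ and $0\le i<r$ with $i\ne i(u)$ | $i,\ i+r$ |
| $[\alpha]_+,\ [\beta]_+,\ [\alpha\beta]_-$ | $0,\ q,\ r$ |
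| $[\beta\alpha]_+,\ [\alpha]_-,\ [\beta]_-$ | $q,\ r,\ r+q$ |
| $[\alpha\beta]_+,\ [\beta\alpha]_-,\ [\gamma]_-$ | $0,\ q,\ r$ |
| $[\gamma]_+$, called the *terminal* | $0$ |

By inspection, this pattern is connected and 2-admissible.

Give $u_\pm$ the *label* $u^{\pm\epsilon_{i(u)}}$. The *weight* of a flag $(y,i)$ is the label of $y$ raised to the power $\epsilon_i$. Thus $[u]_\pm$ has weight $u^{\pm1}$. The product of the weights along every nonterminal strand is $1$, and the terminal has weight $\gamma$.

A *frame* consists of a finite $F$-set $Y$, a permutation $a$ of $Y$, and copies $(\rho_j)_{j\in J}$ of the socket with disjoint images. We require that the spans of all their strands be pairwise disjoint, have no repeated flags, and lie over fixed points of $a$. Disjoint unions of frames are frames.

A $\Phi_a$-orbit without a terminal is *frozen*. The terminals cut the other orbits into *segments*, one starting at each terminal. Segment lengths are integers, since terminals have phase 0.

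**Lemma 3.** *Partition the segments of a frame into blocks. Let $\mu$ be the type whose parts are the lengths of the frozen orbits and the total lengths of the blocks. If $\mu$ is even, it is realizable.*

*Proof.* Index the segments by $J$, and let segment $j$ end at terminal $j\tau$. Choose $\nu\in\mathrm{Sym}(J)$ whose cycles are the blocks. By (1), the type given by $\Phi_a$ is even. Since $\mu$ is also even, the numbers of cycles of $\tau$ and $\nu$ have the same parity. So $\tau^{-1}\nu$ is even. By (Q4), we may specialize $\alpha,\beta$ to elements of $\mathrm{Sym}(J)$ with $\gamma=\tau^{-1}\nu$.

Define $a'$ to send $\rho_j(y)$ to $\rho_{j\cdot\mathrm{label}(y)}(y)$, and to agree with $a$ outside the sockets.

Consider a $\Phi_{a'}$-trajectory entering a nonterminal span at its first flag, in copy $j$. It runs through the corresponding positions in the various copies. At each flag of the strand, the copy index is multiplied by the weight. The product of the weights is 1, so the trajectory leaves exactly where and when the $\Phi_a$-trajectory does. As $j$ varies, these trajectories cover all copies of the span.

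On reaching terminal $j$, a trajectory continues as from terminal $j\gamma$. Thus frozen orbits and segments keep their lengths, and segment $j$ is now followed by segment $j\tau\gamma=j\nu$. Apply (1) to $a'$. ∎

## 5. Many cycles of one length

**Proposition 4.** *For each $k\ge2$ there is a positive multiple $D_k$ of $k$ with the following properties.*

(a) *The type consisting of $D_k/k$ cycles of length $k$ is realizable.*

(b) *An even type of degree $n$, with $s$ points outside its $k$-cycles, is realizable if $n\ge(s+D_k)(D_k+1)$.*

*Proof.* Form a pattern from $r+1$ sockets and one further element $o$, the *hub*. Keep the nonterminal strands of the sockets. For $0\le i<r$, form a *hub strand* $i$ consisting of:

- the flag $(o,i)$ at position $i$;
- a terminal at position $r$, if $i\le q$;
- a terminal at position $2r$, if $i\ge q$.

Each terminal is used once. The pairs of positions that occur are $(i,r)$ with $i\le q$, $(i,2r)$ with $i\ge q$, and $(r,2r)$. So the pattern is 2-admissible.

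Let $Z$ be given by Proposition 2(a), and put $D_k=|Z|$. This proves (a).

Add a point $*$ fixed by $F$, and let $a$ be the transposition $(o\ *)$. By faithfulness, this gives a frame $Z^+$ of size $D_k+1$. Its frozen orbits have length $k$. The two terminals of hub strand $q$ bound a segment of length 1. We claim that all other segments have length $k$.

Let $t_i^-$ and $t_i^+$ be the positions of the first and last terminals in hub strand $i$. From the last terminal, the trajectory reaches $(o,i)$ in $kr+i-t_i^+$ steps. It then steps to $(*,i+1)$ and continues as the $\Phi$-trajectory of $(o,i+1)$.

For $i<r-1$ we have $t_{i+1}^-=t_i^+$, so the segment has
$$(kr+i-t_i^+)+1+(t_{i+1}^--i-1)=kr$$
steps. For $i=r-1$ it has $(kr+r-1-2r)+1+r=kr$ steps. This proves the claim.

For (b), choose $u\equiv n\pmod{D_k}$ with $s\le u<s+D_k$. Then $n=u(D_k+1)+vD_k$ for an integer $v\ge0$. Take $u$ copies of $Z^+$, and $v$ copies of $Z$ regarded as a frame with no sockets and $a=\mathrm{id}$.

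There are $u$ segments of length 1. All other segments and all frozen orbits have length $k$. Use $s$ unit segments to form the required parts different from $k$. Since $u\equiv n\equiv s\pmod k$, the remaining unit segments can be grouped in blocks of $k$. Apply Lemma 3. ∎

## 6. Long cycles and the proof of Theorem A

**Lemma 5.** *For some $D$ there are frames $B$ and $B^+$, of sizes $D$ and $D+1$, with no frozen orbits, such that $B$ has a segment of length 1.*

*Proof.* Form a pattern from a hub $o$ and $3r$ sockets. This time hub strand $i$ has $(o,i)$ at position $r+i$, and terminals at positions $0$, $3r$ and $4r$. The pattern is 5-admissible. Take a faithful copy in $H\backslash F$ as in Proposition 2(b).

Let $R_0$ be a finite connected subgraph of the Schreier graph that carries its fundamental group. Choose it to contain the paths of all spans, including their first and last $x$-edges. The rest of the Schreier graph consists of trees hanging from $R_0$.

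Call the distance from $R_0$ the *depth*, and let $R$ be the subgraph on the vertices of depth at most $\ell$. Each generator defines a partial injection on these vertices. Extend it to a permutation by adding *new edges*, obtaining a finite $F$-set $Z$. New edges join vertices of depth $\ell$.

Consider the cyclically reduced closed path in $Z$ given by a cycle of $w$. It uses a new edge, because $w$ has no finite orbit on $H\backslash F$. We need two further properties.

1. *It uses an $x$-edge outside $R_0$.* Indeed, none of the $\ell$ edges following a new edge lies in $R_0$.

2. *Its cyclic sequence of new edges is a cyclically reduced word.* Otherwise it has a subpath $fPf^{-1}$, where $f$ is new and $P$ is a nonempty reduced loop in $R$ based at depth $\ell$. Such a loop must begin with the unique path of length $\ell$ to $R_0$, and end with the reverse of that path. Then a cyclic permutation of $w$ equals the inverse of another. This is impossible, since no nontrivial element of a free group is conjugate to its inverse.

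Let $c$ be the number of cycles of $w$ on $Z$. By property 2, they determine nontrivial elements of the free group on the new edges. By residual finiteness, that group has a finite quotient $Q$ in which each of these elements has order at least $c$.

Form the covering $F$-set $Z\times Q$. Old edges preserve the second coordinate, and a new edge multiplies it by its image in $Q$. This set contains $|Q|$ disjoint copies of $R_0$, and hence $|Q|$ hubs. It has at most $c\cdot|Q|/c=|Q|$ cycles of $w$. So fewer than $|Q|$ of its $\Phi$-orbits lack a terminal.

On each such orbit, use property 1 to choose an $x$-edge outside the copies of $R_0$. Let $f_1,\dots,f_t$ be the distinct chosen edges, so $t<|Q|$. Choose distinct hubs $o_1,\dots,o_t$ and put
$$a=(o_1\,f_1)\cdots(o_t\,f_t).$$
This defines a frame $B$ on $Z\times Q$. The terminals at positions $3r$ and $4r$ bound a segment of length 1.

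We check that no $\Phi_a$-orbit is frozen.

- An orbit avoiding the flags over the support of $a$ is a $\Phi$-orbit. It contains a terminal, by the choice of the $f_j$.
- An orbit through $(o_j,i)$ has just come from the terminal at position $0$ of that hub strand.
- An orbit through $(f_j,i)$ continues as the $\Phi$-trajectory of $(o_j,i)$, and reaches the terminal at position $3r$.

To obtain $B^+$, add a point $*$ fixed by $F$, and let $a$ also exchange $*$ with an unused hub. The same argument applies. ∎

Put $L=2D^2$. Call a cycle *long* if its length is at least $L$, and *short* otherwise.

**Proposition 6.** *An even type with $s$ points in short cycles and at least $4Ds$ points in long cycles is realizable.*

*Proof.* Let $m_1,m_2,\dots$ be the long parts. Since $\lfloor m_j/(2D)\rfloor\ge m_j/(4D)$, we can choose integers $0\le b_j\le m_j/(2D)$ with sum $s$. Then $m_j-b_j(D-1)\ge D^2$, so
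$$m_j=b_j(D-1)+u_jD+v_j(D+1)$$
for some integers $u_j,v_j\ge0$.

For each $j$, take $b_j+u_j$ copies of $B$ and $v_j$ copies of $B^+$. Set aside a unit segment from each of $b_j$ copies of $B$. The other segments form one block of length $m_j$. Group the $s$ segments set aside into the short parts, and apply Lemma 3. ∎

**Proof of Theorem A.** Put $D_1=1$ and $S=\sum_{1\le k<L}D_k$. By *trimming at $k$* we mean removing $k$-cycles, $D_k/k$ at a time, until fewer than $D_k$ points lie in $k$-cycles. Each removed batch is realizable, and hence even. So trimming preserves evenness, and it suffices to realize a trimmed type.

Let $\mu$ be an even type. If at least $4DS$ points lie in long cycles, trim at every $k<L$ and apply Proposition 6.

Otherwise, provided $\mu$ moves sufficiently many points in terms of $w$, there is $k$ with $2\le k<L$ such that at least
$$(4DS+S+D_k)(D_k+1)$$
points lie in $k$-cycles. Trim at every other length below $L$. At most $4DS+S$ points now lie outside the $k$-cycles, so Proposition 4(b) applies. ∎

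## 7. Proof of Theorem B

Now let $w$ be as in Theorem B, of length $\ell$, and put $\lambda=1/16$. If $\ell\le16$, no generator occurs twice, and $w$ is surjective on every group. So assume $\ell>16$.

We use the following standard consequence of Greendlinger's lemma and the classification of bigons [St].

> **(Q6)** Suppose a reduced word $U$ shares no subword longer than $(1-3\lambda)\ell$ with a cyclic permutation of $w^{\pm1}$. Then every word equal to $U$ in $G_1$ has length at least $\lambda|U|$.

Indeed, a reduced diagram between $U$ and a geodesic is a ladder. Each face has at most two interior arcs, so it has more than $\lambda\ell$ edges on the geodesic.

**Two walls crossing once.** Let $X$ be the presentation complex of $G_1$, with a round disc as its 2-cell. Mark the points at $1/4$ and $3/4$ along each edge. The boundary of the disc then has $2\ell$ equally spaced marked points, joined in pairs by $\ell$ diameters. Choose diameters $\delta_1,\delta_2$ cutting the boundary into four arcs, each of length at least $(\ell-1)/4>3\lambda\ell$.

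Define a finite graph $\Lambda$ mapping to $X$. A vertex is a marked point of $X$ together with a direction along its edge. An edge is a diameter together with a choice of side. It joins its two endpoints, each directed towards the chosen side. The edge-ends at a vertex correspond bijectively to the passages of the boundary of the disc through that marked point.

For $i=1,2$, take a separate copy $\Lambda_i$ of a component containing an edge over $\delta_i$. Identify the midpoints of these two edges to obtain a connected graph $\Gamma\to X$. Call the midpoints of edges *centres*, and regard them as vertices too.

**Lemma 7.** *The map $\Gamma\to X$ lifts to an embedding in a finite cover of $X$.*

*Proof.* Call the translates of the axis of $w$ in the Cayley tree of $F$ *lines*. Distinct lines overlap in length less than $\lambda\ell$.

Let $f_0,c_1,f_1,\dots,c_m,f_m$ be a reduced path in the universal cover $\widetilde\Gamma$, with centres $c_j$. Replace each passage through a centre by a shortest boundary arc, and lift to the Cayley tree. We obtain consecutive segments $P_j$ on lines $L_j$, with
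$$L_j\ne L_{j+1},\qquad 3\lambda\ell<|P_j|\le\ell/2.$$
When $m\ge2$, we also allow $P_m$ to be replaced by any segment of $L_m$ with the same initial point and length at most $\ell/2$.

Cancellation between consecutive segments removes less than $\lambda\ell$ from each. So the reduced path is $P=P'_1\cdots P'_m$, with $P'_j\subseteq P_j$ and $|P'_j|>\lambda\ell$ for $j<m$.

A line containing some $P'_j$ with $j<m$ must be $L_j$, and so meets $P$ in length less than $\ell/2+2\lambda\ell$. Any other line meets $P$ within two consecutive pieces, and hence in length less than $\ell/2+\lambda\ell$. After extending $P$ to end at vertices, all overlaps have length less than
$$\ell/2+2\lambda\ell+2<(1-3\lambda)\ell.$$
By (Q6), applied to subwords, $P$ embeds in $\widetilde X$, and the distance between its ends grows at least linearly in $m$.

Thus distinct marked vertices of $\widetilde\Gamma$ have distinct images in $\widetilde X$. For $m\ge2$, varying $P_m$ shows that the image of $f_0$ is not on the boundary of the 2-cell of $c_m$. It is on the boundary of the 2-cell of $c_1$, so distinct centres have distinct images too. Hence $\widetilde\Gamma\to\widetilde X$ is injective, and $\pi_1\Gamma$ is an undistorted subgroup of $G_1$.

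So $\Gamma$ embeds in $\pi_1\Gamma\backslash\widetilde X$. Only finitely many elements outside $\pi_1\Gamma$ move a given compact fundamental domain of $\widetilde\Gamma$ to meet itself. By (Q2) and (Q3), some finite-index subgroup contains $\pi_1\Gamma$ and excludes them all. It gives the required cover. ∎

Let $Z$ be this cover, with vertex set $V$. One 2-cell of $Z$ contains two crossing diameters of $\Gamma$. Every other 2-cell contains at most one. Every passage of the boundary of a 2-cell through $\Gamma$ is an endpoint of such a diameter.

Fix an even $m\ge\max(6,N(w))$, and let $\alpha,\beta\in A_m$. Let $F$ act on $V\times\{1,\dots,m\}$ by following the edges of $Z$ in the first coordinate. On crossing a vertex of $\Lambda_1$, apply $\alpha$ to the second coordinate if moving in that vertex's direction, and $\alpha^{-1}$ otherwise. Do the same with $\beta$ at $\Lambda_2$. Every generator acts by an even permutation, since $m$ is even and $\alpha,\beta\in A_m$.

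The boundary of a 2-cell enters the chosen side of a diameter once and leaves it once. So $w$ acts trivially on all fibres $\{v\}\times\{1,\dots,m\}$ but one. On that fibre it acts as a conjugate of $[\alpha^{\pm1},\beta^{\pm1}]$, with signs independent of $\alpha,\beta$. By (Q4), this can have any even cycle type.

Therefore, for $n\ge m|V|$, every element of $A_n$ moving at most $m$ points lies in $w(A_n)$. Theorem A supplies all the others. ∎

## 8. Proof of Corollary C

(i) An $e$-th root of $\sigma$ moves every point moved by $\sigma$. Apply Theorem A to the root. The converse is immediate.

For the other parts, put $m=2e$. A permutation whose cycle lengths are coprime to $m$ is even, and is the $e$-th power of one of its own powers.

(ii) Let $a_n>0$ be the proportion of $S_n$ with all cycle lengths congruent to 1 modulo $m$, and put $a_0=1$. Considering the cycle through a given point gives
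$$na_n=\sum_{1\le j\le n,\ j\equiv1\ (m)}a_{n-j}.$$
So $b_n=na_n$ satisfies $b_n=b_{n-m}+b_{n-1}/(n-1)$ for $n>m$. Hence $b_n\ge b:=\min(b_1,\dots,b_m)>0$, and then $b_n\ge b_{n-m}+b/(n-1)$. Therefore $b_n\to\infty$. By (i), $|w(A_n)|\ge a_n\,n!-n^{N(v)}$ for large $n$, which proves (ii).

(iii) For the first assertion, take a cycle whose length lies in $(n-m,n]$ and is congruent to 1 modulo $m$.

By the Chinese remainder theorem, a large even $n$ is a sum of two positive integers coprime to $m$, and a large odd $n$ is a sum of three. Part (i) gives the second assertion.

Finally, let $w=x^3$ and let $n$ be an odd multiple of 3. Every element of $A_n$ has an odd number of cycles, and an $n$-cycle is not a cube. So three cycles are needed. ∎
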